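\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\fin}{\mathrm{fin}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rank}{rank}

\numberwithin{equation}{section}
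\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{Arithmetic cohomology theories of automorphic forms and limits of large discrete series representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which tempered representations of $\Sp_{2n}(\R)$, and of other groups of Hermitian type, can be detected by a cohomology theory of automorphic forms whose Hecke action is defined over $\Qb$. They are exactly the discrete series and their non-degenerate limits. This follows from an obstruction that applies to every simply connected semisimple group with equal rational and real ranks. We also show that for $n\ge 3$ the modular forms for a limit of large discrete series of $\Sp_{2n}(\R)$ never have an algebraic structure. On $\Sp_4$, Maass forms of eigenvalue $1/4$ occur as cuspidal components for a non-degenerate limit.
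\end{abstract}

\section{Introduction}

The arithmetic of holomorphic Siegel modular forms rests on the fact that their spaces are defined over $\Qb$, compatibly with the Hecke operators. It is an old problem to find such a structure for non-holomorphic forms. For example, the Hecke eigenvalues of a Maass cusp form of Laplace eigenvalue $1/4$ are expected to be algebraic (cf.~\cite{Clo90}). The standard way to prove a statement of this kind is to realize the form in a cohomology group with a rational structure. Two theories are known to have one, Betti cohomology and coherent cohomology, and neither sees these Maass forms. Carayol \cite{Car98} and Green, Griffiths and Kerr \cite{GGK13,Ker14} have studied a further candidate. In this paper we consider all cohomology theories of automorphic forms at once, and find how far the method can go.

The model is the following classical result (cf.~\cite{Shi75}).

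\begin{thm}\label{classical}
For every weight $k$ and level $N$, the space of holomorphic Siegel modular forms of degree $n$, weight $k$ and level $N$ has a $\Qb$-structure stable under the Hecke operators.
\end{thm}

Let $\cA(G)^U$ be the space of automorphic forms of level $U$ on a semisimple group $G$ over $\Q$. By a \emph{cohomology theory} we mean any sequence $F=(F^i)_{i\in\Z}$ of linear functors from $(\g,K)$-modules to vector spaces with long exact sequences. The Hecke operators act on $F^i(\cA(G)^U)$. If these spaces are always finite dimensional with a Hecke-stable $\Qb$-structure, then $F$ is \emph{arithmetic}; Definition \ref{def-arith} in fact asks for less. We say that $F$ \emph{detects} a representation $V$ if $F^i(V)\ne0$ for some $i$. For the symplectic group our main theorem reads as follows.

\begin{thm}\label{intro-main}
Let $G=\Sp_{2n}$ and let $V$ be an irreducible tempered representation of $G(\R)$. The following are equivalent.
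\begin{enumerate}
\item Some arithmetic cohomology theory detects $V$.
\item $V$ is a discrete series representation or a non-degenerate limit of discrete series.
\item Coherent cohomology detects $V$.
\end{enumerate}
\end{thm}

The general obstruction is Theorem \ref{main-general}. It gives the same equivalence for other groups of Hermitian type. For split groups over an imaginary quadratic field, it shows that Betti cohomology already detects every tempered representation with integral infinitesimal character that an arithmetic theory can detect. See Theorem \ref{main-iff}.

One may also ask for the direct analogue of Theorem \ref{classical} for the space
\[
\cL_V(U)=\Hom_{(\g,K)}(V,\cA(G)^U)
\]
of modular forms of type $V$. Horinaga and Narita \cite{HN23} studied this space for the large discrete series $\cD_\lambda$ of $\Sp_4(\R)$. They found that the cuspidal components along the maximal parabolic subgroups come from holomorphic and anti-holomorphic elliptic modular forms. This changes on the walls of the chamber, even for limits that coherent cohomology detects. Let $\cD_{(k,0)}$, $k\geq 1$, be the limit of large discrete series of $\Sp_4(\R)$ with minimal $K$-type $(k+1,0)$. It is non-degenerate.

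\begin{thm}\label{intro-large}
\begin{enumerate}
\item Let $n\ge3$, and let $V$ be a large discrete series representation of $\Sp_{2n}(\R)$ or a limit of these. The spaces $\cL_V(U)$ have Hecke-stable $\Qb$-structures for all $U$ if and only if $V$ is a discrete series representation.
\item Let $n=2$ and $V=\cD_{(k,0)}$. For small $U$, the space $\cL_V(U)$ has no Hecke-stable $\Qb$-structure. If $k>2$, every cuspidal representation of $\SL_2(\A)$ generated by Maass forms of weight $0$ and eigenvalue $1/4$ occurs in the cuspidal support of a modular form of type $V$.
\end{enumerate}
\end{thm}

For other split groups, and for the exact structure in (2), see \S\ref{sec-main}.

The simplest case of the obstruction is classical. For an even primitive Dirichlet character $\chi\neq1$, let $E_s$ be the Eisenstein series of weight $0$ with Laplace eigenvalue $1/4-s^2$ and Hecke eigenvalues $\chi(p)p^s+p^{-s}$. Its derivative $E_0'$ at $s=0$ again has eigenvalue $1/4$, and
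\[
T_pE_0'=(\chi(p)+1)E_0'+(\chi(p)-1)\log p\cdot E_0 .
\]
By Baker's theorem, these operators cannot all be defined over $\Qb$. We show that such Jordan blocks arise at every zero of the Plancherel density. They lie in a direct summand of $\cA(G)$, and no cohomology theory can remove them without also killing the representation to be detected.

It was known that degenerate limits have no coherent cohomology, and Goldring showed that degeneracy persists under functorial transfer (see \cite{Gol16}). Those results concern particular theories. In the positive direction, besides \cite{Har90,BHR94,Su18}, Pollack \cite{Pol24} has constructed algebraic structures on quaternionic cusp forms without cohomology. Our use of the six exponentials theorem follows the case of Hecke characters (cf.~\cite{Wal82}). Logarithms in generalized eigenforms, and the Baker--Brumer theorem, appear in the $p$-adic theory of weight one forms \cite{BD16,DLR15}. The occurrence of Maass forms in Theorem \ref{intro-large} resembles the predicted occurrence of even Galois representations in the mod $p$ cohomology of $\GL_n(\Z)$ \cite{AS00}.

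We do not decide whether the Hecke eigenvalues of Maass cusp forms are algebraic. The obstruction lies in the Eisenstein part, and Remark \ref{scope} states what it leaves open.

\section{Notation}

\subsection{Basic notation}

Let $\A=\R\times\A_\fin$ be the ad\`ele ring of $\Q$, and let $\Qb$ be the algebraic closure of $\Q$ in $\C$. Throughout, $G$ is a simply connected semisimple group over $\Q$ such that
\begin{equation}\label{rank}
\rank_\Q G=\rank_\R G .
\end{equation}
Examples are split groups, the groups $\SU(p,q)$ of Hermitian forms of Witt index $\min(p,q)$ over an imaginary quadratic field $E$, and Weil restrictions of split groups over $E$.

Fix a minimal parabolic subgroup and a maximal split torus $A_0$ in it. Let $K\subset G(\R)$ be a maximal compact subgroup whose Cartan involution inverts $A_0(\R)$, and let $\g$ be the complexified Lie algebra of $G(\R)$. We identify admissible representations with their $(\g,K)$-modules. Parabolic induction is normalized.

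Let $P=MN$ be a standard parabolic subgroup. We write $A_M$ for the split component of $M$ and $A_M^\infty$ for the identity component of $A_M(\R)$. Put $\fa_M=X_*(A_M)\otimes\R$, and let $H_P\colon G(\A)\to\fa_M$ be the usual height function. We have $M(\R)=M(\R)^1\times A_M^\infty$. By (\ref{rank}), this is the Langlands decomposition, and every parabolic subgroup of $G(\R)$ is conjugate to some $P(\R)$. Put $W(M)=N_{G(\Q)}(M)/M(\Q)$.

For a root $\alpha$ of $A_M$, let $\alpha^\vee\in\fa_M$ be the vector orthogonal to $\ker\alpha$ with $\alpha(\alpha^\vee)=2$. An element $\nu\in\fa_{M,\C}^*$ is \emph{dominant} if $\operatorname{Re}\langle\nu,\alpha^\vee\rangle\ge0$ for all roots $\alpha$ in $N$. It is \emph{rational} if it takes rational values on $X_*(A_M)$.

\subsection{Arithmetic cohomology theories}

Let $\cA(G)$ be the space of automorphic forms on $G(\Q)\backslash G(\A)$, and let $U\subset G(\A_\fin)$ be a compact open subgroup. Take a finite set $S$ of primes outside which $U$ is a product of hyperspecial subgroups $U_p$. Let $\cH_p$ be the spherical Hecke algebra at $p$ \emph{with coefficients in $\Qb$}, and put $\cH^S=\bigotimes'_{p\notin S}\cH_p$. This algebra acts on $\cA(G)^U$ by $(\g,K)$-endomorphisms.

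We call a complex $\cH^S$-module $Y$ \emph{algebraic} if $\dim_{\Qb}\cH^Sy<\infty$ for all $y\in Y$. A finite dimensional module with an $\cH^S$-stable $\Qb$-structure is algebraic. So is any subquotient of an algebraic module.

\begin{dfn}\label{def-arith}
Let $\Phi$ be a $\C$-linear covariant functor from all $(\g,K)$-modules to complex vector spaces. It is \emph{arithmetic} if for every $U$ there is an $S$ such that the $\cH^S$-module $\Phi(\cA(G)^U)$ is algebraic.

A \emph{cohomology theory} is a sequence $F=(F^i)_{i\in\Z}$ of $\C$-linear covariant functors that takes short exact sequences to long exact sequences. It is \emph{arithmetic} if every $F^i$ is. It \emph{detects} $V$ if $F^i(V)\ne0$ for some $i$.
\end{dfn}

It is enough to test small $U$, because $\cA(G)^U$ is a direct summand of $\cA(G)^{U'}$ for $U'\subset U$. The functors $\Ext^i_{(\g,K)}(Y,-)$ form a cohomology theory for any module $Y$. Three other examples will be used.
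\begin{itemize}
\item \emph{Betti cohomology} is $H^i(\g,K;-\otimes E)$ for an algebraic representation $E$ of $G$. It is arithmetic by Franke's theorem \cite{Fra98}.
\item \emph{Coherent cohomology}, for $G$ of Hermitian type, is $H^i(\mathfrak{k}\oplus\mathfrak{p}^-,K;-\otimes\kappa)$ for an irreducible representation $\kappa$ of $K$. By Su's theorem \cite{Su18}, applied on a connected component, its value on $\cA(G)^U$ is the cohomology of the canonical extension of an automorphic vector bundle. This has a Hecke-stable $\Qb$-structure \cite{Har90}, so the theory is arithmetic.
\item The \emph{automorphic cohomology} of \cite{Car98,GGK13} is computed by $H^i(\fb,T_c;-\otimes\C_\mu)$. Here $T_c$ is a compact Cartan subgroup, $\mu$ is a character of it, and $\fb$ is a Borel subalgebra containing its Lie algebra.
\end{itemize}

\section{Representations of real groups}

\subsection{Induced representations with logarithms}

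Let $\tau$ be an irreducible admissible representation of $M(\R)^1$ and let $\nu\in\fa^*_{M,\C}$. The group $A_M^\infty\cong\fa_M$ acts by translation on the space $e^\nu\C[\fa_M]$ of polynomial multiples of $e^\nu$. Put
\[
I(\tau,\nu)=\Ind_{P(\R)}^{G(\R)}(\tau\otimes e^\nu)\ \subset\
J(\tau,\nu)=\Ind_{P(\R)}^{G(\R)}\bigl(\tau\otimes e^\nu\C[\fa_M]\bigr).
\]
Let $\cO$ be the ring of formal power series on $\fa_{M,\C}^*$ at $0$, with maximal ideal $\fm$. Thus $\fa_M\subset\fm$ and $\fm/\fm^2=\fa_{M,\C}$. We let $y\in\fa_M$ act on the polynomial factor as the derivative in the direction $y$. This extends to an action of $\cO$ on $J(\tau,\nu)$ by $(\g,K)$-endomorphisms. Hence $\Phi(J(\tau,\nu))$ is an $\cO$-module for every linear functor $\Phi$.

\begin{lem}\label{koszul}
A cohomology theory that detects $I(\tau,\nu)$ also detects $J(\tau,\nu)$.
\end{lem}
\begin{proof}
The polynomial de Rham complex of $\fa_M$ is a translation-equivariant resolution of $\C$. Inducing it gives an exact sequence
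\[
0\to I(\tau,\nu)\to J(\tau,\nu)\to J(\tau,\nu)\otimes\fa_M^*\to\cdots\to J(\tau,\nu)\otimes\textstyle\bigwedge^{r}\fa_M^*\to0,
\]
where $r=\dim\fa_M$. Break it into short exact sequences. If all $F^i$ vanish on $J(\tau,\nu)$, then they vanish on each kernel, starting from the right, and so on $I(\tau,\nu)$.
\end{proof}

\subsection{Degenerate roots}

Let $\delta$ be a discrete series representation of $M(\R)^1$. For a reduced root $\alpha$ of $A_M$, let $M_\alpha\supset M$ be the Levi subgroup with $\fa_{M_\alpha}=\ker\alpha$. We call $\alpha$ \emph{degenerate} for $(\delta,\nu)$ if the following hold:
\begin{itemize}
\item $\langle\nu,\alpha^\vee\rangle=0$;
\item $W(M)$ has a non-trivial element $s_\alpha$ represented in $M_\alpha$, and $s_\alpha\delta\cong\delta$;
\item the representation of $M_\alpha(\R)^1$ unitarily induced from $\delta$ is irreducible.
\end{itemize}
These are the roots at which the rank one Plancherel density vanishes (cf.~\cite{KS80}). The next lemma is the local source of the obstruction.

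\begin{lem}\label{free}
Suppose that a simple root $\alpha$ of $P$ is degenerate for $(\delta,\nu)$. Then there is a decomposition $J(\delta,\nu)=J^+\oplus J^-$ of $(\g,K)$-modules such that $\alpha^\vee\in\cO$ maps $J^+$ isomorphically onto $J^-$. Consequently, for any linear functor $\Phi$,
\[
\fm\,\Phi(J(\delta,\nu))=0\quad\Longrightarrow\quad\Phi(J(\delta,\nu))=0 .
\]
\end{lem}
\begin{proof}
Write $\fa_M=\R\alpha^\vee\oplus\fa_{M_\alpha}$, and let $x$ be the coordinate along $\alpha^\vee$. Let $J'$ be the representation of $M_\alpha(\R)^1$ induced from $\delta\otimes\C[x]$. Since $\alpha$ is simple and $\langle\nu,\alpha^\vee\rangle=0$, the module $J(\delta,\nu)$ is induced from $J'\otimes e^\nu\C[\fa_{M_\alpha}]$. It therefore suffices to decompose $J'$.

Let $\pi_z$ be the representation of $M_\alpha(\R)^1$ induced from $\delta\otimes e^{zx}$. Realize all $\pi_z$ on one space $X$ in the compact picture, so that the Lie algebra acts polynomially in $z$. The map $f(z)\mapsto\operatorname{Res}_{z=0}e^{zx}f(z)$ gives an isomorphism
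\[
X\otimes\bigl(\C((z))/\C[[z]]\bigr)\cong J' .
\]
On the left, the action is through $\pi_z$, and $\alpha^\vee$ acts as multiplication by $z$.

Since $s_\alpha\delta\cong\delta$, we have the normalized intertwining operators $R(z)\colon X\to X$ of Knapp and Stein \cite{KS80}. On each $K$-type they are holomorphic near $z=0$, and
\[
R(z)\pi_z=\pi_{-z}R(z),\qquad R(-z)R(z)=1 .
\]
As $\pi_0$ is irreducible, $R(0)=\pm1$. After changing the sign we have $R(0)=1$. Define
\[
(\iota f)(z)=R(-z)f(-z).
\]
Then $\iota$ is an involution of the module $J'$, and $\iota z=-z\iota$. Let $J'^{\pm}$ be its eigenspaces. Multiplication by $z$ is surjective on $J'$ and interchanges $J'^+$ and $J'^-$. Its kernel $X\otimes z^{-1}$ lies in $J'^-$, because $R(0)=1$. Thus $z\colon J'^+\to J'^-$ is bijective.

For the last assertion, $\alpha^\vee$ induces an isomorphism $\Phi(J^+)\to\Phi(J^-)$. If this map is zero, both spaces vanish.
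\end{proof}

\begin{lem}\label{simple}
Let $\nu$ be dominant, and suppose that $(\delta,\nu)$ has a degenerate root. Then $I(\delta,\nu)\cong I(\delta',\nu')$ for a conjugate $(M',\delta',\nu')$ of $(M,\delta,\nu)$ such that $M'$ is standard, $\nu'$ is dominant, and some simple root is degenerate.
\end{lem}
\begin{proof}
The roots of $A_M$ orthogonal to $\operatorname{Re}\nu$ are the roots in a standard Levi subgroup $L\supset M$. They include the degenerate root $\alpha$. The representation of $L(\R)$ induced from $\delta\otimes e^\nu$ is unitary up to a twist. Hence it does not depend on the choice of the parabolic subgroup of $L$ with Levi subgroup $M$. Choose one for which $\alpha$ is simple, and conjugate it to a standard one by $L(\Q)$. This does not change $\operatorname{Re}\nu$.
\end{proof}

\subsection{Tempered representations}

We recall some facts from \cite{KS80,KZ82}; see also \cite[Chapter XIV]{Kna01}. An irreducible tempered representation $V$ is a direct summand of some $I(\delta,\nu)$ with $\nu$ imaginary, and $(M,\delta,\nu)$ is unique up to conjugacy. The infinitesimal character of $V$ is real exactly when $\nu=0$. The stabilizer of $(\delta,\nu)$ in $W(M)$ is $W'\rtimes R$, where $W'$ is generated by the reflections in the degenerate roots and $R$ is the $R$-group. We call $V$ \emph{degenerate} if $W'\ne1$.

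We reserve the word \emph{limit} for limits of discrete series with singular Harish-Chandra parameter. As usual, a \emph{non-degenerate limit} is one whose parameter is orthogonal to no compact root. By the theorem of Knapp and Zuckerman, $V$ is induced from a discrete series or a non-degenerate limit on the Levi subgroup $L$ with $\fa_L=(\fa_M)^R$.

\begin{lem}\label{nondeg}
Let $V$ be irreducible and tempered, with real infinitesimal character. Suppose that $V$ is not degenerate.
\begin{enumerate}
\item If $G(\R)$ has a compact Cartan subgroup, then $V$ is a discrete series representation or a non-degenerate limit.
\item If $G(\R)$ is a complex group, then the infinitesimal character of $V$ is regular.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The Cartan involution is conjugation by an element of $K$. It preserves $M(\R)$ and acts as $-1$ on $\fa_M$. It fixes $K\cap M(\R)$ pointwise. Since a discrete series representation is determined by its restriction to that group, it also fixes $\delta$. As $W'=1$, we get $-1\in R$. Hence $(\fa_M)^R=0$ and $L=G$.

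(2) Here $M(\R)^1$ is a compact torus and $\delta$ is a character $\mu$ of it. The infinitesimal character of $V$ is $(\mu/2,-\mu/2)$. All unitary principal series of $\SL_2(\C)$ are irreducible, so every root orthogonal to $\mu$ is degenerate. Thus $\mu$ is regular.
\end{proof}

\section{Embedding of limits of large discrete series into principal series representations}\label{sec-emb}

In this section $G$ is split and almost simple. We show that a large limit usually embeds into an induced representation with a degenerate root, even when the limit itself is non-degenerate.

\subsection{Large constituents of principal series}

Put $T=A_0$, and let $W$ be the Weyl group. For $\lambda\in X^*(T)$ and $\eta\in X^*(T)/2X^*(T)$, let $I_\eta(\lambda)$ be the principal series induced from the character
\[
t\mapsto\lambda(t)\sgn\eta(t)
\]
of $T(\R)$. Thus $I_\eta(\lambda)=I(\sigma,\lambda)$, where $\sigma$ is the restriction of $\lambda+\eta$ to the finite group $T(\R)^1$. For a simple root $\alpha$, the corresponding principal series of $\SL_2(\R)$ is reducible exactly when $\langle\eta,\alpha^\vee\rangle$ is odd. In particular,
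\begin{equation}\label{degcrit}
\alpha\text{ is degenerate if }\langle\lambda,\alpha^\vee\rangle=0\text{ and }\langle\eta,\alpha^\vee\rangle\text{ is even.}
\end{equation}

An irreducible representation is \emph{large} if its annihilator in $U(\g)$ is a minimal primitive ideal. By \cite{Kos78,Vog78}, this is equivalent to having maximal Gelfand--Kirillov dimension, and to having a Whittaker model for some non-degenerate character. For each such character, a principal series has exactly one constituent with a Whittaker model, counted with multiplicity. So its large constituents have multiplicity one, and conjugation by the real points of the adjoint torus permutes them transitively.

Part (1) of the next lemma is due to Vogan (cf.~\cite{Vog78,CS98}).

\begin{lem}\label{large}
Let $\lambda\in X^*(T)$ be dominant.
\begin{enumerate}
\item Every large constituent of $I_\eta(\lambda)$ is a submodule.
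\item For $w\in W$, the modules $I_\eta(\lambda)$ and $I_{w\eta}(\lambda)$ have the same large constituents.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $Y$ be an irreducible submodule. Evaluation at the identity is a non-zero element of the algebraic dual $Y^*$, and it is a highest weight vector of weight $-\lambda-\rho$. Since $\lambda$ is dominant, the Verma module of this highest weight is irreducible. It therefore embeds in $Y^*$. Its annihilator is a minimal primitive ideal, so $Y$ is large. Conjugation by the adjoint torus preserves $I_\eta(\lambda)$, and hence all large constituents are submodules.

(2) We may assume that $w=s_\alpha$ is a simple reflection. If $\langle\eta,\alpha^\vee\rangle$ is even, then $s_\alpha\eta=\eta$. Suppose that it is odd, so that $s_\alpha\eta=\eta+\alpha$. If $\alpha$ is positive on $T(\R)$, the two inducing characters agree.

Otherwise let $Z$ be the kernel of $\alpha$ on $T(\R)$. The subgroup $L^+=Z\cdot\SL_2(\R)$ has index two in $L=M_\alpha(\R)$. The principal series of $L$ attached to $(\eta,\lambda)$ contains $\Ind_{L^+}^{L}(\omega\otimes\cD^+)$, with finite dimensional quotient. Here $\cD^+$ is the holomorphic discrete series or limit of lowest weight $\langle\lambda,\alpha^\vee\rangle+1$, and $\omega$ is the restriction of the inducing character to $Z$. This submodule is unchanged when $\eta$ is replaced by $\eta+\alpha$. A representation induced from a finite dimensional representation of $L$ has no large constituent, and the assertion follows.
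\end{proof}

\subsection{The case of limits of discrete series}

We call a root \emph{exceptional} if $G$ is of type $B_n$ with $n\ge1$ and the root is short. This includes the roots of $\SL_2$ and the short roots of $\Sp_4$.

\begin{prop}\label{embed}
Let $V$ be a large limit of discrete series with dominant infinitesimal character $\lambda\in X^*(T)$. Suppose that $\lambda$ is orthogonal to a root that is not exceptional. Then $V$ embeds into some $I_\eta(\lambda)$ for which a simple root is degenerate.
\end{prop}
\begin{proof}
Since $\lambda$ is dominant, it is orthogonal to a simple root $\alpha$ that is not exceptional. By the subquotient theorem, $V$ is a constituent of a principal series. Conjugate principal series have the same constituents, so $V$ is a constituent of some $I_\eta(\lambda)$. By Lemma \ref{large} and (\ref{degcrit}), it suffices to find a root $\beta\in W\alpha$ with $\langle\eta,\beta^\vee\rangle$ even.

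If $W\alpha$ contains a root system of type $A_2$, it contains three roots with $\beta_1^\vee+\beta_2^\vee=\beta_3^\vee$. One of the three pairings is then even.

The only remaining case is $G=\Sp_{2n}$ with $n\ge2$ and $\alpha$ long. In the usual coordinates, we need one of $\eta_1,\dots,\eta_n$ to be even. Since $V$ is large, all simple roots of its chamber are non-compact \cite[Theorem 6.2]{Vog78}. A discrete series or limit is a constituent of the induced representation obtained by a Cayley transform in a non-compact simple root. For regular parameters this is a consequence of Schmid's character identity (cf.~\cite{SV80}, \cite[Chapter 8]{Vog81}), and for limits it follows by translation.

Apply this to a short simple root. The Levi subgroup is $\GL_2\times\Sp_{2n-4}$, and the inducing representation of $\GL_2(\R)$ is a twist of a discrete series or of its limit. It lies in a principal series that is reducible on $\SL_2(\R)$. Hence $V$ is a constituent of some $I_{\eta'}(\lambda')$ with $\eta_1'-\eta_2'$ odd. We may take for $\eta$ a $W$-conjugate of $\eta'$, and it has an even coordinate.
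\end{proof}

Let $P_J=L_JN_J$ be the Klingen parabolic subgroup of $\Sp_4$, with $L_J=\GL_1\times\SL_2$. Let $\pi_{1/4}$ be the spherical principal series of $\SL_2(\R)$ with parameter $0$. It is generated by the Maass forms of weight $0$ and eigenvalue $1/4$.

\begin{cor}\label{embed4}
For $k\ge1$, the representation $\cD_{(k,0)}$ occurs with multiplicity one, and as a submodule, in
\[
\Ind_{P_J(\R)}^{\Sp_4(\R)}\bigl(\sgn^{k+1}|\cdot|^k\boxtimes\pi_{1/4}\bigr).
\]
\end{cor}
\begin{proof}
The representation $\cD_{(k,0)}$ is a constituent of some $I_\eta((k,0))$. The central element $-1$ acts by $(-1)^{k+1}$ on the former and by $(-1)^{k+\eta_1+\eta_2}$ on the latter. Hence $\eta$ is conjugate to $(1,0)$. The displayed representation is $I_{(1,0)}((k,0))$, so Lemma \ref{large} applies.
\end{proof}

\section{Automorphic forms}

We return to a general $G$ satisfying (\ref{rank}). We realize $J(\tau,\nu)$ in a direct summand of $\cA(G)$, and then study the Hecke action on it.

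\subsection{Cuspidal components}

In what follows, a cuspidal representation $\pi$ of $M(\A)$ is irreducible and trivial on $A_M^\infty$. Let $\cA_\pi(P)$ be the space of $\pi$-isotypic cusp forms on $A_M^\infty N(\A)M(\Q)\backslash G(\A)$. Let $\cJ(\pi,\nu)$ be the span of the functions
\[
q(H_P(g))\,e^{\langle\nu+\rho_P,H_P(g)\rangle}\phi(g),\qquad q\in\C[\fa_M],\ \phi\in\cA_\pi(P).
\]
The cusp forms on $N(\A)M(\Q)\backslash G(\A)$ make up the direct sum of the $\cJ(\pi,\nu)$. Taking the cuspidal part of the constant term gives equivariant maps
\[
c_{\pi,\nu}\colon\cA(G)\longrightarrow\cJ(\pi,\nu).
\]
An automorphic form is determined by its images under these maps for all $P$, $\pi$ and $\nu$, and almost all of the images are zero \cite[I.3]{MW95}.

The ring $\cO$ acts on $\cJ(\pi,\nu)$ by differentiating $q$. Compatibly with the actions of $\cO$ and $(\g,K)$, we have
\begin{equation}\label{copies}
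\cJ(\pi,\nu)^U\cong J(\pi_\infty,\nu)^{\oplus m},
\end{equation}
where $m$ is finite, and positive for small $U$.

An element $h\in\cH_p$ acts on the spherical vectors of $\Ind(\pi_p\otimes e^{\nu+z})$ by a scalar $\theta(h)(z)$ that is holomorphic in $z$. Differentiating in $z$ shows that $h$ acts on $\cJ(\pi,\nu)^U$ as the element $\theta(h)\in\cO$.

We make this explicit when $G$ splits over $\Q_p$. Let $\hat T$ be the maximal torus of the dual group, and let $W\supset W_M$ be the absolute Weyl groups of $G$ and $M$. The Satake transform is an isomorphism $h\mapsto\hat h$ from $\cH_p$ onto $\Qb[\hat T]^W$. Let $t_p\in\hat T(\C)$ represent the Satake parameter of $\pi_p$. Viewing $\fa_{M,\C}^*$ inside the Lie algebra of $\hat T$, we have
\begin{equation}\label{satake}
\theta(h)(z)=\hat h\bigl(t_p\,p^{-\nu-z}\bigr).
\end{equation}

\begin{lem}\label{global}
Every discrete series representation $\delta$ of $M(\R)^1$ is the archimedean component of a cuspidal representation of $M(\A)$.
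\end{lem}
\begin{proof}
Let $M'$ be the derived group of $M$. It is simply connected. By (\ref{rank}), the torus $M/M'$ has equal rational and real ranks. Hence $M(\R)^1/M'(\R)$ is compact, and small congruence subgroups $\Gamma$ of $M(\Q)$ lie in $M'(\Q)$. Let $\delta_0$ be an irreducible summand of $\delta|_{M'(\R)}$. It is a discrete series representation. By the limit multiplicity theorem for cusp forms \cite{Sav89} (see also \cite{Clo86}), it occurs in $L^2_{\rm cusp}(\Gamma\backslash M'(\R))$ for small $\Gamma$. Inducing this space to $M(\R)^1$ gives $L^2_{\rm cusp}(\Gamma\backslash M(\R)^1)$, which therefore contains $\delta$.
\end{proof}

\subsection{Eisenstein series in general position}

We say that $(\pi,\nu)$ is \emph{in general position} if there is an infinite set $\Sigma$ of primes with the following property. For $p\in\Sigma$, the group $G$ splits over $\Q_p$, the representation $\pi_p$ is unramified, and the stabilizers in $W$ of both $t_p$ and $t_pp^{-\nu}$ lie in $W_M$.

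\begin{lem}\label{twist}
For any $(\pi,\nu)$ there is a twist $\pi'$ of $\pi$ by a character such that $\pi'_\infty\cong\pi_\infty$ and $(\pi',\nu)$ is in general position.
\end{lem}
\begin{proof}
Let $\xi=2\rho_P$. It is a rational character of $M$, and so a cocharacter of $\hat T$. Its stabilizer in $W$ is $W_M$. Let $E$ be a finite Galois extension of $\Q$ that splits $G$. Choose a prime $\ell>2|W|$, not dividing $[E:\Q]$, such that no $w\xi-\xi$ with $w\notin W_M$ is divisible by $\ell$. Let $\chi$ be a character of $\Q^\times\backslash\A^\times$ of order $\ell$. Since $\ell$ is odd, $\chi_\infty=1$.

By the Chebotarev density theorem, infinitely many unramified primes $p$ split completely in $E$ and have $\zeta=\chi_p(p)\ne1$. At such a prime, the Satake parameter of $\pi\otimes(\chi^j\circ\xi)$ is $t_p\,\xi(\zeta^j)$. For $w\notin W_M$, the $\ell$ elements $(w\xi-\xi)(\zeta^j)$ are distinct. Hence for each $t\in\{t_p,\,t_pp^{-\nu}\}$, the element $w$ fixes $t\,\xi(\zeta^j)$ for at most one $j$ modulo $\ell$. As $\ell>2|W|$, some $j$ avoids all these coincidences at $p$. One value of $j$ does so for infinitely many $p$.
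\end{proof}

\begin{prop}\label{summand}
If $(\pi,\nu)$ is in general position and $\nu$ is dominant, then $\cJ(\pi,\nu)$ is isomorphic to a direct summand of $\cA(G)$ as a $(\g,K)\times G(\A_\fin)$-module.
\end{prop}
\begin{proof}
We first note that $w\pi\not\cong\pi$ for $1\ne w\in W(M)$. Indeed, for $p\in\Sigma$, the representation $(w\pi)_p$ lies in the unramified principal series with parameter $\tilde wt_p$ for some $\tilde w\in W\smallsetminus W_M$. By assumption $\tilde wt_p\notin W_Mt_p$.

Let $E(\phi,\lambda)$ be the Eisenstein series attached to $\phi\in\cA_\pi(P)$, and let $M(w,\lambda)$ be the intertwining operators in its constant terms. We use the following results of Langlands \cite[IV.1, IV.3]{MW95}.
\begin{itemize}
\item $E(\phi,\lambda)$ is holomorphic wherever all $M(w,\lambda)\phi$ are.
\item $M(w,\lambda)$ is a product of operators of relative rank one. If $\lambda$ is dominant, each factor is evaluated in its closed right half plane.
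\item An operator of relative rank one is holomorphic in that half plane, unless its Weyl element preserves both the Levi subgroup and the cuspidal representation.
\end{itemize}
The exception in the last statement would give, after conjugation, a non-trivial element of $W(M)$ fixing $\pi$. Hence all $M(w,\lambda)$ and $E(\phi,\lambda)$ are holomorphic at $\nu$.

We can therefore define $\mathcal E\colon\cJ(\pi,\nu)\to\cA(G)$ by
\[
\mathcal E\bigl(q(H_P)e^{\langle\nu+\rho_P,H_P\rangle}\phi\bigr)=q(\partial_\lambda)E(\phi,\lambda)\big|_{\lambda=\nu}.
\]
In the domain of convergence this formula is summation over $P(\Q)\backslash G(\Q)$. So $\mathcal E$ is equivariant, by analytic continuation. The constant term of $E(\phi,\lambda)$ along $P$ is
\[
\sum_{w\in W(M)}e^{\langle w\lambda+\rho_P,H_P\rangle}M(w,\lambda)\phi,
\]
and only the term with $w=1$ is $\pi$-isotypic. Thus $c_{\pi,\nu}\circ\mathcal E$ is the identity.
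\end{proof}

\subsection{Transcendence of the Hecke action}

We need two results on transcendental numbers. By Baker's theorem \cite{Bak75}, the logarithms of the primes are linearly independent over $\Qb$. By the six exponentials theorem \cite{Lan66}, if $s\in\C$ and $p^s$ is algebraic for three distinct primes $p$, then $s\in\Q$.

\begin{prop}\label{key}
Let $\Phi$ be an arithmetic functor. Let $\tau$ be the archimedean component of a cuspidal representation of $M(\A)$, and let $\nu$ be dominant. Then
\[
\fm\,\Phi(J(\tau,\nu))=0 .
\]
Moreover, if $\Phi(J(\tau,\nu))\ne0$, then $\nu$ is rational.
\end{prop}
\begin{proof}
By Lemma \ref{twist}, there is a $\pi$ with $\pi_\infty\cong\tau$ such that $(\pi,\nu)$ is in general position. Take $U$ with $m>0$ in (\ref{copies}). By Proposition \ref{summand},
\[
Y=\Phi(\cJ(\pi,\nu)^U)\cong\Phi(J(\tau,\nu))^{\oplus m}
\]
is a Hecke-equivariant direct summand of $\Phi(\cA(G)^U)$. Hence $Y$ is an algebraic $\cH^S$-module for a large enough $S$. We remove $S$ from $\Sigma$.

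Let $v\in Y$ be non-zero, and let $\mathfrak{i}\subset\fm$ be its annihilator in $\cO$. The algebra $\cH^S$ acts on $Y$ through $\theta\colon\cH^S\to\cO$, so
\begin{equation}\label{finite}
\text{the image of $\cH^S$ in $\cO/\mathfrak{i}$ has finite dimension over $\Qb$.}
\end{equation}
In particular, its image in $\cO/\fm=\C$ is $\Qb$. Fix $p\in\Sigma$ and put $t=t_pp^{-\nu}$. By (\ref{satake}), every element of $\Qb[\hat T]^W$ takes an algebraic value at $t$. Hence $t\in\hat T(\Qb)$.

Let $y\in X_*(A_M)$, and view it as a $W_M$-invariant character of $\hat T$. If $\omega$ is the central character of $\pi$, then
\[
y(t)=\omega_p(y(p))\,p^{-\langle\nu,y\rangle}.
\]
The character $\omega\circ y$ is trivial on $\Q^\times\R_{>0}$, and so has finite order. Thus $p^{\langle\nu,y\rangle}$ is algebraic for all $p\in\Sigma$. This gives $\langle\nu,y\rangle\in\Q$ and proves the second assertion.

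Let $W_t\subset W_M$ be the stabilizer of $t$. The orbit $Wt$ consists of algebraic points. By the Chinese remainder theorem, there is an $f\in\Qb[\hat T]$ that has the same $1$-jet at $t$ as $1-y/y(t)$, and has zero $1$-jet at the other points of $Wt$. Define $h\in\cH_p$ by
\[
\hat h=\frac1{|W_t|}\sum_{w\in W}f\circ w .
\]
Since $W_t$ fixes $y$, the function $\hat h$ has the same $1$-jet at $t$ as $1-y/y(t)$. By (\ref{satake}), $\theta(h)(z)$ agrees with $1-p^{-\langle z,y\rangle}$ to first order. In other words,
\[
\theta(h)\equiv(\log p)\,y\pmod{\fm^2}.
\]

Let $\bar y$ be the class of $y$ in $\cO/(\mathfrak{i}+\fm^2)$. By (\ref{finite}), the elements $(\log p)\,\bar y$ with $p\in\Sigma$ span a finite dimensional space over $\Qb$. Baker's theorem forces $\bar y=0$. The elements $y$ span $\fm/\fm^2$, so $\fm=\mathfrak{i}+\fm^2$. By Nakayama's lemma, $\mathfrak{i}=\fm$.
\end{proof}

\subsection{Main theorem}\label{sec-main}

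We begin with the general obstruction.

\begin{thm}\label{main-general}
Let $G$ be a simply connected semisimple group over $\Q$ with $\rank_\Q G=\rank_\R G$.
\begin{enumerate}
\item Let $\delta$ be a discrete series representation of $M(\R)^1$, and let $\nu$ be dominant. If an arithmetic cohomology theory detects $I(\delta,\nu)$, then $\nu$ is rational and $(\delta,\nu)$ has no degenerate root.
\item Let $V$ be irreducible and tempered. Suppose that an arithmetic cohomology theory detects $V$, or that the functor $\Hom_{(\g,K)}(V,-)$ is arithmetic. Then $V$ has real infinitesimal character and is not degenerate.
\end{enumerate}
\end{thm}
\begin{proof}
(1) If there is a degenerate root, we may assume by Lemma \ref{simple} that there is a simple one. By Lemma \ref{koszul}, $F^i(J(\delta,\nu))\ne0$ for some $i$. By Lemma \ref{global} and Proposition \ref{key}, $\nu$ is rational and $\fm$ annihilates $F^i(J(\delta,\nu))$. By Lemma \ref{free}, no simple root is degenerate.

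(2) The representation $V$ is a direct summand of some $I(\delta,\nu)$ with $\nu$ imaginary. A theory that detects $V$ also detects $I(\delta,\nu)$, and a rational imaginary $\nu$ is zero. So the first case follows from (1). In the second case, $\Hom_{(\g,K)}(V,J(\delta,\nu))\ne0$, and the proof of (1) applies to this functor.
\end{proof}

In the following two cases the obstruction is the only one. The first contains Theorem \ref{intro-main}.

\begin{thm}\label{main-iff}
Let $V$ be an irreducible tempered representation of $G(\R)$.
\begin{enumerate}
\item Suppose that $G$ satisfies (\ref{rank}) and is absolutely almost simple of Hermitian type. Then an arithmetic cohomology theory detects $V$ if and only if $V$ is a discrete series representation or a non-degenerate limit. In that case coherent cohomology detects $V$.
\item Suppose that $G$ is the Weil restriction of a split group over an imaginary quadratic field, and that $V$ has integral infinitesimal character. Then an arithmetic cohomology theory detects $V$ if and only if this infinitesimal character is regular. In that case Betti cohomology detects $V$.
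\end{enumerate}
\end{thm}
\begin{proof}
The conditions are necessary by Theorem \ref{main-general} and Lemma \ref{nondeg}. Conversely, discrete series and non-degenerate limits have non-zero coherent cohomology for a suitable $\kappa$, by results of Schmid and Williams (see \cite{Har90,BHR94}). A tempered representation of a complex group with regular integral infinitesimal character has non-zero $(\g,K)$-cohomology for a suitable $E$ \cite[III.5]{BW00}. Both theories are arithmetic.
\end{proof}

We turn to the spaces $\cL_V(U)=\Hom_{(\g,K)}(V,\cA(G)^U)$. They are finite dimensional by Harish-Chandra's theorem. Part (1) below is a standard consequence of known results, and is included for comparison.

\begin{thm}\label{main-large}
Let $G$ be split and almost simple.
\begin{enumerate}
\item If $V$ is a discrete series representation, then every $\cL_V(U)$ has a basis of Hecke eigenvectors with algebraic eigenvalues.
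\item Let $V$ be a large limit of discrete series whose infinitesimal character is orthogonal to a root that is not exceptional. Then, for all sufficiently small $U$ and every $S$, the $\cH^S$-module $\cL_V(U)$ is not algebraic. In particular, it is not a subquotient of any finite dimensional Hecke module with a $\Qb$-structure.
\end{enumerate}
\end{thm}
\begin{proof}
(1) The maps $c_{\pi,\nu}$ embed $\cL_V(U)$ into a finite direct sum of non-zero spaces $\Hom_{(\g,K)}(V,\cJ(\pi,\nu)^U)$. Consider one of them. Let $\mathfrak h$ be a Cartan subalgebra of $\operatorname{Lie}(M)_\C$, and let $\lambda_\pi\in\mathfrak h^*$ be the infinitesimal character of $\pi_\infty$. The center of $U(\g)$ acts on $\cJ(\pi,\nu)$ through $\cO$, by expanding $W$-invariant polynomials at $\lambda_\pi+\nu$. This point represents the infinitesimal character of $V$. It is therefore regular, and $\mathfrak h^*\to\mathfrak h^*/W$ is \'etale there. Hence the annihilator of $V$ in the center generates $\fm$. So $\fm$ annihilates our space, and each $h\in\cH^S$ acts on it by the scalar $\theta(h)(0)$.

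Since $\lambda_\pi+\nu$ is regular and integral, $\nu$ is rational, and $\pi_\infty\otimes e^{\nu-\rho_P}$ has the infinitesimal character of an algebraic representation of $M$. As $\pi_\infty$ is unitary, it is cohomological by Salamanca-Riba's theorem \cite{SR99}. Thus a rational twist of $\pi$ occurs in the Betti cohomology of $M$, and the scalars $\theta(h)(0)$ are algebraic.

(2) Put $\Phi=\Hom_{(\g,K)}(V,-)$. By Proposition \ref{embed}, $V$ embeds into a principal series $I(\sigma,\lambda)$ with $\lambda$ dominant and with a degenerate simple root. Hence $\Phi(J(\sigma,\lambda))\ne0$. By Lemma \ref{free}, $\fm$ does not annihilate this space. By Lemma \ref{global} and Proposition \ref{key}, $\Phi$ is not arithmetic. So there is a $U$ such that $\cL_V(U)$ is not algebraic for any $S$, and the same then holds for all smaller levels.
\end{proof}

The group $\Sp_{2n}$ has no exceptional roots for $n\ge3$, and $(k,0)$ is orthogonal to a long root of $\Sp_4$. This proves Theorem \ref{intro-large}, except for its last assertion. That assertion is contained in the next theorem, which is a counterpart on the wall $\lambda_2=0$ of the structure theorems of \cite{HN23}.

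\begin{thm}\label{main-maass}
Let $G=\Sp_4$ and $k>2$. Let $\mu$ be a character of $\Q^\times\R_{>0}\backslash\A^\times$ with $\mu_\infty=\sgn^{k+1}$, and let $\sigma$ be a cuspidal representation of $\SL_2(\A)$ with $\sigma_\infty\cong\pi_{1/4}$. Consider the automorphic forms with cuspidal support $(L_J,\mu|\cdot|^k\boxtimes\sigma)$ that generate a multiple of $\cD_{(k,0)}$. The space of these forms is isomorphic to
\[
\Bigl(\bigotimes_{p<\infty}\Ind_{P_J(\Q_p)}^{G(\Q_p)}\bigl(\mu_p|\cdot|^k\boxtimes\sigma_p\bigr)\Bigr)\otimes\cD_{(k,0)} .
\]
\end{thm}
\begin{proof}
Put $\pi=\mu\boxtimes\sigma$. It has multiplicity one in the cuspidal spectrum \cite{Ram00}. Since $k>2$, the Eisenstein series $E(\phi,s)$ converge absolutely near $s=k$. Their derivatives there span the space of automorphic forms with the given cuspidal support \cite[Theorem 1.4]{FS98}. The second term of their constant term has exponent $-k$, so $c_{\pi,k}$ maps this space isomorphically onto $\cJ(\pi,k)$.

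Here $\cO=\C[[z]]$. Up to normalization, the Casimir operator acts on $\cJ(\pi,k)$ as $(k+z)^2$ and on $\cD_{(k,0)}$ as $k^2$. The difference generates $\fm$. Hence every copy of $\cD_{(k,0)}$ lies in the kernel of $z$, which is $\Ind_{P_J(\A)}^{G(\A)}(\mu|\cdot|^k\boxtimes\sigma)$. Now apply Corollary \ref{embed4}.
\end{proof}

\begin{rem}
The standard Satake parameter of the forms in Theorem \ref{main-maass} consists of $(\mu_p(p)p^{-k})^{\pm1}$ and the three dimensional parameter of $\sigma_p$. So if all Hecke eigenvalues on the spaces $\cL_V(U)$ were algebraic for a single $V=\cD_{(k,0)}$ with $k>2$, they would be algebraic for all Maass cusp forms of weight $0$ and eigenvalue $1/4$. For the cusp forms of type $V$, algebraicity is known \cite{BHR94}.
\end{rem}

\begin{rem}
The totally degenerate limits of discrete series of $\SU(2,1)$ and $\Sp_4(\R)$ are detected by automorphic cohomology \cite{Car98,Ker14}. Their infinitesimal character is zero, so they are not non-degenerate limits. By Theorem \ref{main-iff}, on the quasi-split rational forms of these groups, the corresponding spaces $H^*(\fb,T_c;\cA(G)^U\otimes\C_\mu)$ are not algebraic Hecke modules for small $U$.

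Tempered transfer to another group does not help. The group $W'$ is the Weyl group of the identity component of the centralizer of the Langlands parameter (cf.~\cite{She82}). So $V$ is degenerate exactly when this component is not a torus, and embeddings of $L$-groups preserve that property. It holds for Maass forms of eigenvalue $1/4$. It also holds for the archimedean parameter of an abelian variety of dimension $d\ge3$, whose centralizer in $\Sp_{2d}(\C)$ is $\mathrm{O}_d(\C)$.
\end{rem}

\begin{rem}\label{scope}
We end with the scope of the results. For tempered $V$, the proof of Theorem \ref{main-general} uses only Eisenstein series on the unitary axis and their derivatives. It remains valid if $\cA(G)$ is replaced by any submodule containing these.

On the other hand, we obtain no obstruction to an algebraic structure defined on the cuspidal part alone, or on compact quotients. Irreducible non-tempered representations are covered only when they are direct summands of some $I(\delta,\nu)$ with $\nu$ dominant. In Theorem \ref{main-large} some exception is needed, as holomorphic forms of weight one on $\SL_2$ show. We have not treated the exceptional walls in higher rank, such as $\lambda_1+\lambda_2=0$, $\lambda\neq0$, for $\Sp_4$.
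\end{rem}

\end{document}
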